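# A short proof of property (QT) for hyperbolic groups and mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bestvina, Bromberg and Fujiwara proved that residually finite hyperbolic groups and mapping class groups act on finite products of quasi-trees with quasi-isometrically embedded orbits. We give a short proof that uses no projection complexes, no axes and no thick distance formula. Our quasi-trees are obtained by adding edges to a Cayley graph. A supplement shows that residual finiteness is unnecessary for hyperbolic groups.

## 1. Introduction

A *quasi-tree* is a connected graph quasi-isometric to a tree. A finitely generated group has *property (QT)* if it acts isometrically on a finite $\ell^1$-product of quasi-trees so that orbit maps are quasi-isometric embeddings. As in [BBF2], the action may permute the factors.

**Theorem A** (Bestvina–Bromberg–Fujiwara [BBF2]). *The following groups have (QT):*

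1. *residually finite hyperbolic groups;*
2. *mapping class groups of closed oriented surfaces with finitely many marked points.*

**Previous proofs.** The proof in [BBF2] extends geodesic segments to axes, separates the stabilisers of these axes, and verifies the projection axioms for them. It then applies the projection complexes of [BBF1], with the modified projections and the distance formula of [BBFS]. For mapping class groups it also needs tight geodesics, a new "thick" distance formula, a construction of pseudo-Anosov axes, and an analysis of their elementary closures.

Tao [T] reproved and generalised the theorem for relatively hierarchically hyperbolic groups. That proof also uses a thick distance formula, quasi-axes and projection complexes. Hagen and Petyt [HP] used projection complexes to treat colourable hierarchically hyperbolic groups whose hyperbolic spaces are already quasi-trees.

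**What is new.** Sections 2–4 prove Theorem A without these tools. There are three changes.

- A one-paragraph induction (Lemma 2) replaces the theory of projection complexes.
- A local-to-global argument (Proposition 3) reduces (QT) to a condition on the finitely many elements of one fixed word length. The local infiniteness of curve graphs then causes no difficulty, so no thick distance formula is needed.
- We project to finite segments instead of axes. Separability of axis stabilisers is replaced by distinguishing finitely many elements in a finite quotient.

We quote Manning's bottleneck criterion, Gromov's tree approximation, and the standard facts about surfaces listed in Section 4. Among the latter, the existence of hierarchy paths takes the place of the Masur–Minsky distance formula, of which we need only a qualitative consequence.

Section 5 is not needed for Theorem A. It proves the following strengthening of part (1), which to our knowledge is new.

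**Theorem B.** *Every hyperbolic group has (QT), by an action that preserves each factor.*

Petyt, Spriano and Zalloum [PSZ2, §1] asked for such embeddings, in quasimedian form, without residual finiteness. A hyperbolic group that is not residually finite has been announced in [O].

**Borrowed ideas.** Removing overlapping translates by acylindricity and residual finiteness is the strategy of [BBF2]. The use of Dehn twists is a form of the centraliser argument credited there to Leininger and McReynolds. Lemma 2 plays the role of the guards of [BBF1]. Following hierarchy paths through each factor appears in [HP]. Section 5 counts copies of a word, as in [EF], using thick walls like the curtains of [PSZ1].

## 2. A criterion for (QT)

Finite groups have (QT), so let $G$ be infinite and finitely generated, with Cayley graph $\Gamma$, word metric $d$ and word length $|\cdot|$. Paths are edge paths, viewed as sequences of vertices. They lie in $\Gamma$ unless we say otherwise.

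Fix a $G$-invariant family of paths, called *straight*, which is closed under taking subpaths and contains a path from any vertex to any other. These will be geodesics or hierarchy paths.

### Adding edges

Let $\mathcal P$ be a family of paths containing every edge of $\Gamma$. Let $T=T(\mathcal P)$ be the graph with vertex set $G$ in which distinct vertices are adjacent if they lie on a common member of $\mathcal P$. Consider the following condition.

> **(B)** If $z$ lies on a straight path from $x$ to $y$, then every path in $\Gamma$ from $x$ to $y$ has a vertex $w$ with $d_T(z,w)\le 1$.

Manning's criterion [Ma, Theorem 4.6] says that a connected graph is a quasi-tree if, for some $\Delta$, any two vertices have a midpoint that lies within $\Delta$ of every path between them.

**Lemma 1.** *If (B) holds, then $T$ is a quasi-tree, and for $z$ on a straight path from $x$ to $y$,*
$$d_T(x,y)\ge d_T(x,z)+d_T(z,y)-4. \tag{1}$$

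*Proof.* Given a $T$-path from $x$ to $y$, replace each edge by a subpath of a member of $\mathcal P$. Each vertex of the resulting $\Gamma$-path is within $T$-distance $1$ of an original vertex. By (B), every $T$-path from $x$ to $y$ therefore passes within $2$ of $z$. Applying this to a $T$-geodesic gives (1).

A straight path is also a $T$-path, so we may choose $z$ on it with $d_T(x,z)=\lfloor d_T(x,y)/2\rfloor$. A vertex of the $T$-geodesic within $2$ of $z$ is within $3$ of the midpoint of that geodesic. So every $T$-path from $x$ to $y$ passes within $7$ of this midpoint, and Manning's criterion applies. ∎

### Gauges

Let $\theta>0$. A pseudometric $\rho$ on $G$ is a *$\theta$-gauge* if:

- **(G1)** $\rho(x,y)\le\theta$ whenever $x,y$ are adjacent in $\Gamma$;
- **(G2)** every straight path from $x$ to $y$ has $\rho$-diameter at most $\rho(x,y)+\theta$;
- **(G3)** if $z$ lies on a straight path from $x$ to $y$, then every path from $x$ to $y$ has a vertex $w$ with $\rho(z,w)\le\theta$.

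Two gauges $\rho,\rho'$ are *$\theta$-transverse* if
$$G=A\cup A'\quad\text{with}\quad \operatorname{diam}_\rho A\le\theta,\quad \operatorname{diam}_{\rho'}A'\le\theta .$$
This is a form of the Behrstock inequality. The action $(h\rho)(x,y)=\rho(h^{-1}x,h^{-1}y)$ of $G$ preserves both notions.

**Lemma 2.** *Let $\mathcal F$ be a set of pairwise $\theta$-transverse $\theta$-gauges, let $z\in G$, and let $\gamma$ be a path. Suppose that each $w\in\gamma$ has $\rho(z,w)>3\theta$ for some $\rho\in\mathcal F$. Then there is a single $\rho\in\mathcal F$ such that $\rho(z,\cdot)$ exceeds $2\theta$ everywhere on $\gamma$ and exceeds $3\theta$ somewhere on $\gamma$.*

*Proof.* Induct on the length of $\gamma=(w_0,\dots,w_n)$. The case $n=0$ is the hypothesis. Let $\rho$ work for $(w_0,\dots,w_{n-1})$ and let $\rho'$ work for $(w_1,\dots,w_n)$. If $\rho=\rho'$ we are done. Otherwise write $G=A\cup A'$ as above, and assume by symmetry that $z\in A$. By (G1), $\rho(z,\cdot)>\theta$ on all of $\gamma$. So $\gamma$ misses $A$ and lies in $A'$. Thus $\rho'(z,\cdot)$ varies by at most $\theta$ on $\gamma$. It exceeds $3\theta$ somewhere, so it exceeds $2\theta$ everywhere. ∎

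**Proposition 3.** *Suppose there are $\theta>0$ and an integer $D\ge1$ with the following property. For each $g\in G$ with $|g|=D$ there are a $\theta$-gauge $\rho_g$ and a finite-index subgroup $H_g\le G$ such that*

- **(a)** *$\rho_g(1,g)>32\theta$;*
- **(b)** *for every $h\in H_g$, the gauge $h\rho_g$ is equal to $\rho_g$ or $\theta$-transverse to it.*

*Then $G$ has (QT).*

*Proof.* Consider the sets $\mathcal F=\{sh\rho_g: h\in H_g\}$, where $s\in G$ and $|g|=D$. There are finitely many of them, say $N$, and $G$ permutes them. By (b), each consists of pairwise $\theta$-transverse gauges.

*The quasi-trees.* Put $T_{\mathcal F}=T(\mathcal P)$, where $\mathcal P$ consists of the paths that have $\rho$-diameter at most $4\theta$ for every $\rho\in\mathcal F$. By (G1), $\mathcal P$ contains every edge. By construction,
$$\rho\le 4\theta\, d_{T_{\mathcal F}}\qquad\text{for all }\rho\in\mathcal F. \tag{2}$$
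If $d_{T_{\mathcal F}}(z,w)\ge2$, then a straight path from $z$ to $w$ is not in $\mathcal P$. So (G2) gives $\rho(z,w)>3\theta$ for some $\rho\in\mathcal F$. Hence, if a path violated (B), Lemma 2 would give one $\rho$ with $\rho(z,\cdot)>2\theta$ along the whole path, contrary to (G3). So (B) holds and Lemma 1 applies.

*The action.* Left multiplication by $s\in G$ is an isomorphism $T_{\mathcal F}\to T_{s\mathcal F}$. Thus $G$ acts isometrically on $\prod_{\mathcal F}T_{\mathcal F}$. The orbit map of $(1,\dots,1)$ is $x\mapsto(x,\dots,x)$, which is $N$-Lipschitz.

*The lower bound.* Take a straight path from $x$ to $y$. Put $x_0=x$, and let $x_i$ be the first vertex after $x_{i-1}$ at distance $D$ from $x_{i-1}$, as long as there is one. This gives $x_0,\dots,x_n$ with $d(x,y)<(n+1)D$.

For each $i\ge 1$, put $g=x_{i-1}^{-1}x_i$ and apply (a) and (2) to the gauge $x_{i-1}\rho_g$. We find that $x_{i-1}$ and $x_i$ are at distance at least $9$ in some factor. One factor $T$ does this for $m\ge n/N$ values of $i$. Cut the straight path at the endpoints of these $m$ pieces. There are at most $2m$ cuts, and by (1) each costs at most $4$. Therefore
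$$d_T(x,y)\ \ge\ 9m-8m\ \ge\ \frac1N\Big(\frac{d(x,y)}{D}-1\Big). \qquad ∎$$

All our gauges come from real functions, by the next lemma.

**Lemma 4.** *Let $F:G\to\mathbb R$ change by at most $k$ along each edge. Suppose that $F(z)$ is within $k$ of the interval between $F(x)$ and $F(y)$ whenever $z$ lies on a straight path from $x$ to $y$. If a pseudometric $\rho(x,y)$ differs from $|F(x)-F(y)|$ by at most $k$, then it is a $\theta$-gauge for every $\theta\ge4k$.*

*Proof.* (G1) is clear. On a straight path from $x$ to $y$, the function $F$ varies by at most $|F(x)-F(y)|+2k$, which gives (G2). The values of $F$ on any path from $x$ to $y$ come within $k$ of every point between $F(x)$ and $F(y)$, which gives (G3). ∎

## 3. Segments, and residually finite hyperbolic groups

In any connected graph with metric $d$, write $(x|y)_z=\frac12\big(d(z,x)+d(z,y)-d(x,y)\big)$. The graph is *$\delta$-hyperbolic* if all vertices satisfy
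$$(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta. \tag{3}$$
For vertices $a,b$ put
$$f_{a,b}(x)=(x|b)_a\in[0,d(a,b)].$$
This function is $1$-Lipschitz, with $f_{a,b}(a)=0$ and $f_{a,b}(b)=d(a,b)$. The *overlap* of geodesics $\sigma=[a,b]$ and $\sigma'=[a',b']$ is
$$\omega(\sigma,\sigma')=|f_{a,b}(a')-f_{a,b}(b')|=|f_{a',b'}(a)-f_{a',b'}(b)|.$$

**Lemma 5.** *There is an integer $c=c(\delta)\ge1$ such that the following hold for all such $\sigma,\sigma'$ and all vertices $x,y,z$ in a $\delta$-hyperbolic graph. Write $\omega=\omega(\sigma,\sigma')$.*

1. *$f_{a,b}(z)$ is within $(x|y)_z+c$ of the interval between $f_{a,b}(x)$ and $f_{a,b}(y)$.*
2. *Either $|f_{a,b}(x)-f_{a,b}(a')|\le\omega+c$ or $|f_{a',b'}(x)-f_{a',b'}(a)|\le\omega+c$.*
3. *If $R\ge0$ and $\omega>R+c$, then $\sigma'$ has two vertices at least $R$ apart, each within $c$ of a vertex of $\sigma$.*

*Proof.* First consider points of a metric tree, with $c=0$. Let $p,p'$ be the nearest-point projections to $\sigma,\sigma'$, so that $f_{a,b}(x)=d(a,p(x))$. This function is monotone on $[x,y]$, and $(x|y)_z=d(z,[x,y])$. This gives part 1.

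The arcs $p(\sigma')$ and $p'(\sigma)$ have length $\omega$. If $p(x)\notin p(\sigma')$, then every arc from $x$ to $\sigma'$ passes through $p(x)$, so $p'(x)=p'(p(x))\in p'(\sigma)$. This gives part 2. If $\omega>0$, then $p(\sigma')=\sigma\cap\sigma'$, which gives part 3.

In general, Gromov's tree approximation [GH, Chapter 2] maps $\sigma\cup\sigma'\cup\{x,y,z\}$ to a metric tree, changing distances by at most a constant depending only on $\delta$. Such a map sends each of the two geodesics to within bounded Hausdorff distance of the arc joining the images of its endpoints. So the three statements hold with an error depending only on $\delta$. ∎

**Proof of Theorem A(1).** Let $\Gamma$ be $\delta$-hyperbolic and let the straight paths be the geodesics. Put $\theta=4c$ and $D=32\theta+1$. For $|g|=D$, choose a geodesic $\sigma=[1,g]$ and set
$$\rho_g(x,y)=|f_{1,g}(x)-f_{1,g}(y)|.$$
This is a $\theta$-gauge by Lemmas 4 and 5(1), and $\rho_g(1,g)=D>32\theta$.

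By residual finiteness, some finite-index subgroup $H$ has no nontrivial element of length at most $2D+c$. For $1\ne h\in H$, the segments $\sigma$ and $h\sigma$ are more than $c$ apart. So $\omega(\sigma,h\sigma)\le c$ by Lemma 5(3) with $R=0$. By Lemma 5(2), $\rho_g$ and $h\rho_g$ are $4c$-transverse. Proposition 3 applies. ∎

## 4. Mapping class groups

Let $G$ be the mapping class group of $\Sigma$. If $\Sigma$ is a sphere with at most four marked points or a torus with at most one, then $G$ is finite or virtually free, and Theorem A(1) applies. We exclude these cases.

### Standard facts

A *subsurface* is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $\Sigma$ itself are allowed. Fix a complete marking $\mu$. For $x\in G$, let $\pi_Y(x)$ be the subsurface projection of $x\mu$ to the curve graph $\mathcal C(Y)$. It is a nonempty set of vertices, and $h\pi_Y(x)=\pi_{hY}(hx)$.

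Let $d_Y(x,y)$ be the Hausdorff distance between $\pi_Y(x)$ and $\pi_Y(y)$. This is a pseudometric on $G$, and $hd_Y=d_{hY}$. The following hold for a constant $E=E(\Sigma)$.

**(M1) Curve graphs** [MM1], [MM2, §2]. Each $\mathcal C(Y)$ is $E$-hyperbolic, and $\operatorname{diam}(\pi_Y(x)\cup\pi_Y(y))\le E$ when $d(x,y)\le1$. If $Y$ is an annulus, some map $\mathcal C(Y)\to\mathbb R$ changes distances by at most $E$.

**(M2) Hierarchy paths** [MM2]; see [BHS, Theorems 4.4 and 11.1]. Any two elements of $G$ are joined by a path with the following property. If $x,z,y$ occur on it in this order, then $(x'|y')_{z'}\le E$ for every $Y$ and all $x'\in\pi_Y(x)$, $y'\in\pi_Y(y)$, $z'\in\pi_Y(z)$.

This is the Morse lemma applied to the usual statement, that hierarchy paths project to uniform unparametrised quasi-geodesics. We call every path with this property *straight*. The family is $G$-invariant and closed under taking subpaths.

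**(M3) Properness** [MM2, Theorem 6.12]. We have $\sup_Y d_Y(1,g)\to\infty$ as $|g|\to\infty$.

**(M4) Transversality.** There is a finite-index subgroup $G_0\le G$ such that, if $h\in G_0$ and $hY\ne Y$, then $G=A\cup A'$ with $\operatorname{diam}\pi_Y(A)\le E$ and $\operatorname{diam}\pi_{hY}(A')\le E$.

Indeed, the topological colouring lemma [BBF1, Proposition 5.8] gives $G_0$ such that $\partial Y$ and $\partial(hY)$ intersect for all such $h$. The Behrstock inequality [Be, Theorem 4.3] then says that every marking projects uniformly near $\partial(hY)$ in $\mathcal C(Y)$, or uniformly near $\partial Y$ in $\mathcal C(hY)$.

**(M5) Acylindricity** [Bo]. For every integer $r\ge 0$ there is $R\ge0$ with the following property. If $Y$ is not an annulus and $u,v\in\mathcal C(Y)$ are at least $R$ apart, then the elements of $\operatorname{Stab}(Y)$ moving both $u$ and $v$ by at most $r$ induce only finitely many automorphisms of $\mathcal C(Y)$.

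(When $\mathcal C(Y)$ is the Farey graph, this is elementary. The edges separating $u$ from $v$ form a finite chain. If $d(u,v)\ge2r+3$, one of them, $e$, is more than $r$ from both $u$ and $v$. For $h$ as above, $h^{-1}e$ again separates $u$ from $v$, and only finitely many automorphisms preserve an edge.)

**(M6) Residual finiteness** [Gr]. The group $G$ is residually finite.

### Proof of Theorem A(2)

Take $c=c(E)$ from Lemma 5 and $R$ from (M5) with $r=2c$. Put
$$k=3E+c,\qquad \theta=4k+2R.$$
By (M3), choose $D$ so that every $g$ with $|g|=D$ has a subsurface $Y$ with $d_Y(1,g)>32\theta+2E$. Fix such $g$ and $Y$. We find $\rho=\rho_g$ and $H=H_g$ as in Proposition 3.

**Case 1: $Y$ is an annulus.** Take $\rho=d_Y$ and $H=G_0$. Let $F(x)$ be the image of any point of $\pi_Y(x)$ under the map $\mathcal C(Y)\to\mathbb R$. By (M1) and (M2), Lemma 4 applies, so $\rho$ is a $\theta$-gauge. Condition (a) holds by the choice of $Y$. For $h\in H$, either $hY=Y$ and $h\rho=\rho$, or (M4) gives transversality. So (b) holds.

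**Case 2: $Y$ is not an annulus.** Choose curves $a\in\pi_Y(1)$ and $b\in\pi_Y(g)$, and a geodesic $\sigma=[a,b]$ in $\mathcal C(Y)$. Put
$$F(x)=\min f_{a,b}(\pi_Y(x)),\qquad \rho(x,y)=|F(x)-F(y)|.$$
By (M1), (M2) and Lemma 5(1), Lemma 4 applies, so $\rho$ is a $\theta$-gauge. Condition (a) holds because $F(1)=0$ and
$$F(g)\ge d(a,b)-E\ge d_Y(1,g)-2E>32\theta.$$
For $h\in G$, the gauge $h\rho$ is given by the same construction with $(hY,ha,hb)$ in place of $(Y,a,b)$.

Call $h\in\operatorname{Stab}(Y)$ *overlapping* if $\omega(\sigma,h\sigma)>R+c$. For such $h$, Lemma 5(3) gives vertices $u,v,u',v'$ of $\sigma$ with
$$d(u,v)\ge R,\qquad d(hu,u')\le c,\qquad d(hv,v')\le c.$$
There are finitely many such quadruples. If $h_0$ and $h$ have the same quadruple, then $h_0^{-1}h$ moves $u$ and $v$ by at most $2c$. So by (M5) the set of curves
$$Q=\{a,b\}\cup\{ha,\,hb : h\text{ overlapping}\}$$
is finite.

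Distinct curves $\alpha$ have distinct Dehn twists $\tau_\alpha$, and $\tau_{h\alpha}=h\tau_\alpha h^{-1}$ [FM, §3.3]. By (M6), choose a homomorphism $q$ from $G$ to a finite group that is injective on $\{\tau_\alpha:\alpha\in Q\}$. Put $H=G_0\cap\ker q$. For $h\in H$ there are three possibilities.

- If $hY\neq Y$, then $\rho$ and $h\rho$ are $\theta$-transverse by (M4).
- If $hY=Y$ and $h$ is not overlapping, they are $\theta$-transverse by Lemma 5(2), applied to one point of each $\pi_Y(x)$. Indeed, each $x\in G$ has $F(x)$ within $R+2c+E$ of $f_{a,b}(ha)$, or satisfies the corresponding bound for $h\rho$, and $2(R+2c+E)\le\theta$.
- If $h$ is overlapping, then $ha,hb\in Q$, while $q(\tau_{ha})=q(\tau_a)$ and $q(\tau_{hb})=q(\tau_b)$. Hence $ha=a$ and $hb=b$, so $h\rho=\rho$.

Thus (b) holds, and Proposition 3 completes the proof of Theorem A. ∎

## 5. Supplement: all hyperbolic groups

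We prove Theorem B. The only lemma we use from above is Lemma 1, with geodesics as the straight paths. Instead of separating the translates of a segment, we show that they are too sparse to form long chains.

Let $\Gamma$ be $\delta$-hyperbolic, with $\delta\ge1$ an integer. Repeated bisection in (3) gives
$$(p_0|p_\ell)_z\ge\min_i\,(p_{i-1}|p_i)_z-\delta\lceil\log_2\ell\rceil. \tag{4}$$
Let $V$ be the number of elements of length at most $10\delta$. Choose an integer $K$ so large that, with $M=2V(K+6\delta)$,
$$3\delta+\delta\lceil\log_2(4M+1)\rceil\le K. \tag{5}$$
Put $L=3K+6\delta$.

Fix $g$ with $|g|=L$. A *copy* is a pair $(a,b)$ with $a^{-1}b=g^{\pm1}$. A path *crosses* this copy if it has vertices $u,v$ with $f_{a,b}(u)\le\delta$ and $f_{a,b}(v)\ge L-\delta$. Since $f_{b,a}=L-f_{a,b}$, we may swap $a$ and $b$ to arrange that $u$ precedes $v$.

Let $T_g=T(\mathcal P)$, where $\mathcal P$ consists of the paths that cross no copy. This family contains all edges and is $G$-invariant. So $G$ acts on $T_g$, and the diagonal map $G\to\prod_{|g|=L}T_g$ is a Lipschitz orbit map.

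### The lower bound

Suppose a geodesic from $x$ to $y$ contains, in order, $m$ subsegments $[a_i,b_i]$ with disjoint interiors and $a_i^{-1}b_i=g$. Then $f_{a_i,b_i}$ equals $0$ at $x$ and $L$ at $y$. So every $T_g$-path from $x$ to $y$ has an interior vertex in each set
$$S_i=\{w:\delta<f_{a_i,b_i}(w)<L-\delta\}.$$
These sets are disjoint. Indeed, if $w\in S_i\cap S_j$ with $i<j$, then $(w|a_i)_{a_j}\ge(w|a_i)_{b_i}>\delta$ and $(w|b_j)_{a_j}>\delta$. By (3) this contradicts $(a_i|b_j)_{a_j}=0$.

Hence $d_{T_g}(x,y)\ge m$. Cutting a geodesic into pieces of length $L$ gives
$$\sum_{|g|=L}d_{T_g}(x,y)\ge\lfloor d(x,y)/L\rfloor .$$

### Each $T_g$ is a quasi-tree

We verify (B). By invariance we may take $z=1$, and we write $(x|y)$ for $(x|y)_1$.

Call $b$ a *marker* if some copy $(a,b)$ has $(1|b)_a\le3\delta$. In that case
$$|b|-L\le|a|\le|b|-L+6\delta,\qquad (a|b)\ge|a|-3\delta. \tag{6}$$
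In particular $|b|\ge3K$. The *shadow* of $b$ is the set of $w$ with $(1|w)_b\le2\delta$, or equivalently $(w|b)\ge|b|-2\delta$. Such $w$ satisfy $|w|\ge|b|-2\delta$.

**Step 1.** *If $d_{T_g}(1,w)\ge2$, then $w$ lies in the shadow of a marker.*

A geodesic from $1$ to $w$ crosses some copy $(a,b)$, with $u$ preceding $v$. From $(u|b)_a\le\delta$ and $(v|b)_a\ge L-\delta$, inequality (3) gives $(u|v)_a\le2\delta$. Symmetrically, $(u|v)_b\le2\delta$. Extending the geodesic $[u,v]$ does not increase these products, so $(1|v)_a\le2\delta$ and $(1|w)_b\le2\delta$. Finally, (3) and $(v|b)_a\ge L-\delta$ give $(1|b)_a\le3\delta$.

**Step 2.** *For $x\in G$ and $r\in\mathbb Z$, at most $M$ markers $b$ satisfy $r\le|b|<r+K$ and $(b|x)\ge r-2K$.*

By (6), the corresponding $a$ has $r-L\le|a|<r-2K$. This leaves $K+6\delta$ possible lengths. By (3) and (6), $(a|x)\ge|a|-4\delta$. So two such elements $a,a'$ of equal length have $(a|a')\ge|a|-5\delta$, that is, $d(a,a')\le10\delta$. There are therefore at most $V$ of each length, and each $a$ gives at most two markers.

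**Step 3.** *Let $r\in\mathbb Z$. If each vertex $w_i$ of a path $(w_0,\dots,w_n)$ lies in the shadow of a marker $b_i$ with $|b_i|\ge r$, then $(w_0|w_n)\ge r-K$.*

The integer $\max_i|w_i|-r$ is at least $-2\delta$. Take a counterexample that minimises it. Truncate the path at the first index $n$ with $(w_0|w_n)<r-K$. Then $(w_0|w_i)\ge r-K-1$ for all $i$, so (3) gives $(b_i|w_0)\ge r-2K$. Call $i$ *low* if $|b_i|<r+K$ and *high* otherwise. By Step 2, at most $M$ distinct markers occur at low indices.

Divide $0,\dots,n$ into consecutive blocks, from left to right. A block that starts at a low index $i$ ends at the last $j$ with $b_j=b_i$. A block that starts at a high index continues as long as the indices are high. There are at most $M$ blocks of the first kind, and no two blocks of the second kind are consecutive. So there are at most $2M+1$ blocks. Their ends satisfy the following bounds.

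- The two ends of a block of the first kind lie in one shadow, so their product is at least $r-3\delta$.
- The two ends of a block of the second kind have product at least $r$, by minimality applied with $r+K$ in place of $r$.
- Between consecutive blocks, $(w_i|w_{i+1})\ge|w_i|-1\ge r-3\delta$.

The ends of the blocks form a chain from $w_0$ to $w_n$ with at most $4M+1$ links. By (4) and (5), $(w_0|w_n)\ge r-K$, a contradiction.

**Conclusion.** Suppose that $1$ lies on a geodesic from $x$ to $y$, so that $(x|y)=0$. If a path from $x$ to $y$ violated (B), then Step 1 and Step 3 with $r=3K$ would give $(x|y)\ge2K>0$. So (B) holds, and $T_g$ is a quasi-tree by Lemma 1. This proves Theorem B. ∎

**Remark.** By the proof of Lemma 1, each geodesic of $\Gamma$ lies within $T_g$-distance $2$ of any $T_g$-geodesic with the same endpoints. So centres of triangles map uniformly close to centres of triangles, and the embedding is quasimedian.
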